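\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\Cs}{C^\infty_{0,\sigma}}
\newcommand{\Vh}{\widehat V}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\nl}[2]{\|#2\|_{L^{#1}}}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}

\title[Density of divergence free test functions]{Divergence free test functions are dense in every bounded domain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider an arbitrary bounded open set $\Om\subset\R^n$, $n\geq2$, and an exponent $1<q<\infty$. Nothing is assumed about the boundary. We prove that every divergence free vector field in $W^{1,q}_0(\Om)$ is a limit of smooth divergence free fields compactly supported in $\Om$. In particular, the Stokes problem with no-slip condition has a unique solution in every bounded open set. The density also holds in sets of finite measure, in the exterior of any compact set and, if $q\leq n/(n-1)$, in every open set. It can fail for $q=1$.
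\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the no-slip condition for an incompressible fluid surrounded by irregular walls and obstacles. We want to know whether a divergence free field which vanishes \emph{on} the boundary can be approximated by divergence free fields which vanish \emph{near} the boundary.

We first set up the problem. Let $\Om$ be an open subset of $\R^n$, $n\geq2$, and let $\Cs(\Om)$ be the space of smooth divergence free vector fields with compact support in $\Om$. As usual $W^{1,q}_0(\Om)$ is the closure of $C_0^\infty(\Om)$ for the norm $\nl q{u}+\nl q{\na u}$, and its elements are extended by zero to $\R^n$. There are two natural spaces of incompressible velocities with no-slip condition:
\begin{equation*}
V^q(\Om)=\text{closure of }\Cs(\Om)\text{ in }W^{1,q},\qquad
\Vh^q(\Om)=\{u\in W^{1,q}_0(\Om)\ ;\ \dive u=0\}.
\end{equation*}
The first is contained in the second, and the question is whether
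\begin{equation}\label{equal}
V^q(\Om)=\Vh^q(\Om).
\end{equation}

This is in fact a uniqueness question. Assume that $\Om$ has finite measure and consider, for $f\in H^{-1}(\Om)$, the Stokes problem
\begin{equation}\label{stokes}
-\Delta u+\na p=f,\quad \dive u=0\quad\text{in }\mathcal D'(\Om),\qquad u\in H^1_0(\Om).
\end{equation}
The Lax--Milgram lemma and de Rham's theorem give a solution in $V^2(\Om)$. The solutions of the homogeneous problem are the elements of $\Vh^2(\Om)$ which are orthogonal to $V^2(\Om)$ for the scalar product $\int\na u:\na v$. So the velocity in \eqref{stokes} is unique if and only if \eqref{equal} holds with $q=2$.

The importance of \eqref{equal} was brought out in 1976 by Heywood \cite{heywood} and by Ladyzhenskaya and Solonnikov \cite{ls}. Heywood showed that it fails for $q=2$ when $\Om\subset\R^3$ consists of two half-spaces joined by an aperture, because fluid can travel through the aperture from one infinity to the other. For bounded Lipschitz domains \eqref{equal} is classical, see \cite{temam,galdi}. More generally, it holds when the divergence has a bounded right inverse, as in the work of Bogovski\u{\i} \cite{bog}, and this covers John domains \cite{adm}. A single outward cusp can destroy the existence of such an inverse. We refer to \cite[Chapter III]{galdi} for the history of the subject. To our knowledge, it has remained open whether \eqref{equal} holds in every bounded domain, even for $n=q=2$.

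More is known in the plane, where one can use the stream function together with the spectral synthesis theorem in Sobolev spaces \cite{hw,ah}. \v{S}ver\'ak \cite{sverak} obtained \eqref{equal} for $q=2$ in bounded planar domains whose complement has finitely many components. The most general result that we know of is due to Del Nin and Wu. For first order Sobolev spaces it contains the following statement.

\begin{teo}[\cite{dw}]
Let $\Om\subset\R^2$ be bounded and open. Then \eqref{equal} holds in each of the following cases:
\begin{itemize}
\item $2<q<\infty$ and $\partial\Om$ has zero Lebesgue measure;
\item $1<q\leq2$ and $\R^2\setminus\Om$ is a finite disjoint union of closed sets, each of which is connected or Ahlfors regular of some dimension $d\in[0,2)$.
\end{itemize}
\end{teo}

The condition on $\partial\Om$ in the first case can be weakened, and \cite{dw} also treats higher order Sobolev spaces and H\"older spaces, which we do not discuss. We go further in two directions: we remove every hypothesis on the boundary, and we allow any dimension. Our main result is the following.

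\begin{teo}\label{th1}
Let $n\geq2$, $1<q<\infty$ and let $\Om\subset\R^n$ be open. Then $V^q(\Om)=\Vh^q(\Om)$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\Om$ has finite measure;
\item[(b)] $\R^n\setminus\Om$ is bounded;
\item[(c)] $q\leq n/(n-1)$.
\end{enumerate}
\end{teo}

By the discussion above, we obtain:

\begin{cor}
If $\Om\subset\R^n$ is an open set of finite measure and $f\in H^{-1}(\Om)$, then there is exactly one velocity field $u$ solving \eqref{stokes}.
\end{cor}

Case (c) shows that $V^2(\Om)=\Vh^2(\Om)$ for every open subset of the plane. The bound on $q$ in (c) is optimal: for $q>n/(n-1)$ a field decaying like $|x|^{1-n}$ is in $L^q$ at infinity, and the aperture domain is a counterexample, see \cite[Section III.4]{galdi}. The condition $q>1$ cannot be dropped either. In Section \ref{counter} we exhibit a bounded planar domain with $V^1(\Om)\neq\Vh^1(\Om)$.

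Theorem \ref{th1} is a consequence of a description of $V^q(\Om)$ which is valid in all open sets.

\begin{teo}\label{mainthm}
Let $n\geq2$, $1<q<\infty$ and let $\Om\subset\R^n$ be open. A vector field $u$ belongs to $V^q(\Om)$ if and only if there are vector fields $u_j\in C_0^\infty(\Om)$ such that
\begin{equation}\label{hyp}
u_j\to u\quad\text{in }W^{1,q}\qquad\text{and}\qquad\dive u_j\to0\quad\text{in }L^1.
\end{equation}
\end{teo}

Let us deduce Theorem \ref{th1}. Let $u\in\Vh^q(\Om)$ and let $u_j\in C_0^\infty(\Om)$ tend to $u$ in $W^{1,q}$. Then $\dive u_j\to0$ in $L^q(\Om)$, which gives \eqref{hyp} in case (a). For the other cases, take $\zeta\in C_0^\infty(B(0,2))$ equal to $1$ on $B(0,1)$ and set $\zeta_a=\zeta(\cdot/a)$ and $U_a=\{a<|x|<2a\}$. As $j\to\infty$, we have $\zeta_au_j\to\zeta_au$ in $W^{1,q}$ and $\dive(\zeta_au_j)\to u\cdot\na\zeta_a$ in $L^1$. As $a\to\infty$, we have $\zeta_au\to u$ in $W^{1,q}$, and in case (c)
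\begin{equation*}
\nl1{u\cdot\na\zeta_a}\leq Ca^{n-1-\frac nq}\|u\|_{L^q(U_a)}\to0.
\end{equation*}
A diagonal sequence then satisfies \eqref{hyp}. In case (b), the function $u\cdot\na\zeta_a$ has zero integral because $\dive u=0$ in $\R^n$. By \cite{bog} and scaling, it is the divergence of some $w_a\in W^{1,q}_0(U_a)$ with $\nl q{w_a}+a\nl q{\na w_a}\leq C\|u\|_{L^q(U_a)}$. For large $a$, the field $\zeta_au-w_a$ belongs to $\Vh^q(\Om\cap B(0,2a))$, hence to $V^q(\Om)$ by case (a). It tends to $u$ as $a\to\infty$.

A cut-off problem related to Theorem \ref{mainthm} is solved in the paper of He and Iftimie \cite{hi} on a small rigid body in a planar fluid. To make a test function $\na^\perp\psi$ vanish near a small disk, they normalize $\psi$ to be zero at the center and multiply it by a logarithmic cut-off. The field is thus switched off gradually. It loses only a small fraction of its size across each dyadic annulus, and the normalization ensures that the term which restores the divergence free condition is no larger than this fraction. As a result, the divergence free cut-off costs no more than the scalar one, up to a constant.

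Our cut-off near an arbitrary closed obstacle is also gradual. A duality argument first approximates $u$ by a rough divergence free field $b$ such that $|b|\leq\varphi$, where the scalar function $\varphi$ is compactly supported in $\Om$ and $\na\varphi$ is controlled in $L^q$. The function $\varphi$ takes the place of the logarithmic cut-off. Starting from a mollification of $b$, we go down the scales, and at each scale we remove a fraction of the field proportional to the relative oscillation of $\varphi$. Where this fraction reaches $1$, we replace the field by a finer mollification of $b$. The difficulty is that the fluid removed at one place has to pass somewhere else, and there it may meet other parts of the obstacle. If the velocity could grow by a fixed factor at each scale, all estimates would be lost. We prevent this with cut-offs that are elongated in the direction of the flow, and with the observation that, since $q>1$, a cut-off is only needed near sets of dimension less than $n-1$.

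Several tools have antecedents elsewhere. The duality argument is a form of the continuous max-flow min-cut theorem \cite{strang}. Solving the divergence equation by averaging over segments goes back to \cite{bog}. Constructions which proceed scale by scale with anisotropic cut-offs were used by Bourgain and Brezis \cite{bb}, and our envelopes over scales are in the spirit of Netrusov's proof of spectral synthesis, see \cite[Chapter 10]{ah}.

The paper is organized as follows. Section \ref{sectnot} contains the notation and two elementary lemmas. The cut-off at a single scale is built in Section \ref{defcutof}. In Section \ref{iter} we iterate it and estimate the gradient of the resulting field. We pass to the limit in Section \ref{paslim}, and Section \ref{counter} treats the case $q=1$.

\section{Notation and preliminary results}\label{sectnot}

Norms and integrals are taken over $\R^n$ unless otherwise stated, and $B(x,a)$ is the open ball of center $x$ and radius $a$. Until the end of Section \ref{paslim} we fix $1<q<\infty$ and
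\begin{equation*}
r=\min\Bigl(\frac{1+q}2,\frac32\Bigr),\qquad \kappa=\frac{r-1}4,\qquad\gamma=n-1-\kappa,\qquad R=2n+5.
\end{equation*}
Thus $1<r<q$ and $0<\gamma<n-1$. The letter $C$ denotes constants which depend only on $n$ and $q$. A dependence on a further parameter is shown by a subscript, as in $C_M$. For a kernel $P$ and $\ell>0$ we write $P_\ell=\ell^{-n}P(\cdot/\ell)$. We fix a nonnegative $\rho\in C_0^\infty(B(0,1/2))$ of integral $1$ and we set $C_1=\nl1{\na\rho}$. The Hardy--Littlewood maximal operator is denoted by $\cM$.

Let $\varphi\geq0$ be a compactly supported Lipschitz function, not identically zero. We introduce the kernels
\begin{equation*}
P(x)=c_n(1+|x|)^{-2n-3},\qquad Q(x)=(1+|x|)^{-n-1},
\end{equation*}
where $c_n$ is such that $\int P=1$, and we define
\begin{equation}\label{defFg}
F_\ell=P_\ell*\varphi,\qquad g_\ell=\bigl(Q_\ell*|\na\varphi|^r\bigr)^{1/r},\qquad G=\bigl(\cM|\na\varphi|^r\bigr)^{1/r}.
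\end{equation}
The functions $F_\ell$ and $g_\ell$ are continuous and positive. Since $r<q$, the maximal theorem gives
\begin{equation}\label{maxG}
\nl qG\leq C\nl q{\na\varphi}.
\end{equation}

\begin{lem}\label{avlem}
The following properties hold for all $\ell>0$ and $x,y\in\R^n$.
\begin{enumerate}
\item[(i)] If $\lambda=1+|x-y|/\ell$, then $F_\ell(x)\leq\lambda^{2n+3}F_\ell(y)$ and $g_\ell(x)\leq\lambda^{n+1}g_\ell(y)$.
\item[(ii)] If $\ell/M\leq t\leq\ell$, then $F_\ell\leq C_MF_t$ and $g_t\leq C_Mg_\ell$.
\item[(iii)] We have $|\na F_\ell|+|\partial_\ell F_\ell|\leq Cg_\ell$, $g_\ell\leq CG$ and $|F_\ell-\varphi|\leq C\ell G$.
\item[(iv)] If $0<t\leq\ell$, then $\int_{B(x,2R\ell)}g_t^r\leq C\ell^ng_\ell(x)^r$.
\item[(v)] If $\varphi=0$ on $B(x,\ell)$, then $F_\ell(x)\leq C\ell g_\ell(x)$.
\end{enumerate}
\end{lem}
\begin{proof}
Claims (i) and (ii) follow from the corresponding pointwise inequalities between the kernels. For (iii), we differentiate $F_\ell(x)=\int P(y)\varphi(x-\ell y)\,dy$ and use $(1+|y|)P(y)\leq CQ(y)$ and H\"older's inequality. The bound $g_\ell\leq CG$ holds because $Q$ is radial, decreasing and integrable. Since $F_t\to\varphi$ as $t\to0$, we get
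\begin{equation}\label{Fphi}
|F_\ell-\varphi|\leq C\int_0^\ell g_t\,dt\leq C\ell G.
\end{equation}

To prove (iv) we may take $\ell=1$. For $t\leq1$, the function $\mathbf 1_{B(0,2R)}*Q_t$ is bounded by $C$ everywhere and by $C|x|^{-n-1}$ for $|x|\geq4R$. It is therefore bounded by $CQ$, which gives (iv). Finally, under the assumption of (v), claim (i) shows that $F_\ell(x)$ is at most $C$ times the mean of $|F_\ell-\varphi|$ on $B(x,\ell)$. We conclude with the first inequality in \eqref{Fphi}, H\"older's inequality and (iv).
\end{proof}

The second lemma quantifies what is gained by stretching a cut-off in one direction.

\begin{lem}\label{anilem}
Let $e$ be a unit vector, let $N\geq1$ and let $T$ be the linear map such that $Te=e/N$ and $T$ is the identity on $e^\perp$. For all $\ep>0$ and $x\in\R^n$,
\begin{equation*}
\frac1N\int\frac{dx'}{|x-x'|^{n-1}(\ep^2+|Tx'|^2)^{\frac{\gamma+1}2}}\leq\frac{\theta_N}{(\ep^2+|Tx|^2)^{\frac\gamma2}},
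\end{equation*}
where $\theta_N$ depends only on $n,q,N$ and tends to $0$ as $N\to\infty$.
\end{lem}
\begin{proof}
Set $y=Tx$ and $z=T(x-x')$. The left-hand side becomes
\begin{equation*}
\int k_N(z)\,(\ep^2+|y-z|^2)^{-\frac{\gamma+1}2}\,dz,\qquad k_N(z)=|T^{-1}z|^{1-n}.
\end{equation*}
This is homogeneous of degree $-\gamma$ in $(\ep,y)$, so we may assume that $\ep^2+|y|^2=1$. Recall that $\gamma+1=n-\kappa$. The second factor in the integral is bounded by $C$ for $|z|\leq1/2$ and by $C|z|^{\kappa-n}$ for $|z|\geq2$. In between, it is at most $|y-z|^{\kappa-n}$, which is bounded in $L^p(B(0,2))$ for some $p>1$. So the integral is bounded by
\begin{equation*}
\theta_N=C\Bigl(\int_{|z|\leq1/2}k_N+\|k_N\|_{L^{p'}(1/2<|z|<2)}+\int_{|z|\geq2}k_N(z)|z|^{\kappa-n}\,dz\Bigr).
\end{equation*}
We have $k_N(z)\leq|z|^{1-n}$, and $k_N(z)\to0$ whenever $z\cdot e\neq0$. Since $\kappa<n-1$, dominated convergence shows that $\theta_N\to0$.
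\end{proof}

\section{Cut-off near the obstacle}\label{defcutof}

The main step towards Theorem \ref{mainthm} is the following statement. It says that a rough divergence free field dominated by $\varphi$ can be regularized without leaving a neighborhood of the support of $\varphi$, at a cost which does not depend on this neighborhood.

\begin{prop}\label{prop}
Let $\varphi\geq0$ be Lipschitz with compact support, and let $b$ be a measurable vector field such that $\dive b=0$ in $\R^n$ and $|b|\leq\varphi$. Let $\ell>0$ and $b_0=\rho_\ell*\rho_\ell*b$. For every open set $\Om\supset\supp\varphi$ there exists $z\in\Cs(\Om)$ such that
\begin{equation*}
\nl q{\na z}+\frac1\ell\nl q{z-b_0}\leq C\bigl(\nl q{\na b_0}+\nl q{\na\varphi}\bigr).
\end{equation*}
The constant $C$ depends only on $n$ and $q$.
\end{prop}

Its proof occupies this section and the next. Here we describe one step of the construction, which goes from the scale $1$ to a smaller scale $\ep$. Given a divergence free field $v$, we remove at least a fraction $\delta_i$ of it near each point $x_i$ of a sparse family. We then restore the divergence free condition by a corrector $Y$. The important point is the factor $1/8$ in \eqref{Ybound}: up to an error governed by the density of the points, the corrector is smaller than what has been removed.

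\begin{lem}\label{cutlem}
There exists $c_*=c_*(n,q)>0$ with the following property. Let $0<\ep\leq1$ and assume that
\begin{itemize}
\item $A:\R^n\to(0,\infty)$ satisfies $A(x)\leq(1+|x-y|)^{2n+3}A(y)$ for all $x,y$;
\item $v\in\Cs(\R^n)$ satisfies $|v|+|\na v|\leq(2+C_1)A$;
\item $(x_i)$ is a finite family of points with weights $\delta_i\in(0,1]$ such that
\begin{equation*}
m(x):=\ep^\gamma\sum_{|x_i-x|\leq R}\delta_i\leq c_*\qquad\text{for all }x\in\R^n.
\end{equation*}
\end{itemize}
Then there exist a Lipschitz function $\chi:\R^n\to[0,1]$ and a bounded vector field $Y$ such that
\begin{enumerate}
\item[(i)] $\dive(Y-\chi v)=0$, and $Y=0$ where $\dist(\cdot,\supp v)>R$;
\item[(ii)] $\chi\geq\delta_i$ on $B(x_i,2\ep)$, and if $\delta_i=1$ then $Y=0$ on this ball;
\item[(iii)] $\chi\leq C\ep^{-\gamma}m$ and
\begin{equation}\label{Ybound}
|Y|\leq A\Bigl(\frac\chi8+Cm\Bigr).
\end{equation}
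\end{enumerate}
\end{lem}
\begin{proof}
The proof involves two large constants $C_0$ and $N$, which depend only on $n$ and $q$. They are chosen before $c_*$. Until they are fixed, $C$ does not depend on them.

\smallskip
\emph{Step 1: the cut-off.} Choose unit vectors $e_i$ such that $v(x_i)=|v(x_i)|e_i$, and let $T_i$ be the map associated with $e_i$ and $N$ in Lemma \ref{anilem}. Note that $|x|/N\leq|T_ix|\leq|x|$. Let $\zeta\in C_0^\infty(B(0,3);[0,1])$ be equal to $1$ on $B(0,2)$. We define
\begin{gather*}
\omega_i(x)=\frac{\ep^\gamma}{(\ep^2+|T_i(x-x_i)|^2)^{\frac\gamma2}},\qquad\eta_i(x)=\zeta(x-x_i)\,\omega_i(x),\\
S=C_0\sum_i\delta_i\eta_i,\qquad\chi=\min(1,S),\qquad\cG=\{S<1\}.
\end{gather*}
We have $\chi\leq C_0\ep^{-\gamma}m$. If $C_0\geq5^{\gamma/2}$, then $\chi\geq\delta_i$ on $B(x_i,2\ep)$. Since $\int\eta_i\leq C_N\ep^\gamma$, we also have
\begin{equation}\label{intS}
\int_{B(y,2n+2)}S\leq C_0C_N\,m(y)\qquad\text{for all }y.
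\end{equation}
The divergence to be corrected is
\begin{equation*}
f=\dive(\chi v)=\mathbf 1_{\cG}\,v\cdot\na S.
\end{equation*}

\smallskip
\emph{Step 2: estimate of $f$.} For every vector $a$,
\begin{equation*}
|a\cdot\na\omega_i(x)|\leq\gamma|T_ia|\,\ep^\gamma\bigl(\ep^2+|T_i(x-x_i)|^2\bigr)^{-\frac{\gamma+1}2}.
\end{equation*}
If $|x-x_i|\leq1/N$, then $|T_iv(x)|\leq|v(x_i)|/N+|v(x)-v(x_i)|\leq CA(x_i)/N$. If $|x-x_i|>1/N$, then $\omega_i(x)+|\na\omega_i(x)|\leq C_N\ep^\gamma$. Consequently
\begin{equation*}
|v\cdot\na\eta_i|(x)\leq A(x_i)\,\ep^\gamma\Bigl(\frac CN\bigl(\ep^2+|T_i(x-x_i)|^2\bigr)^{-\frac{\gamma+1}2}+C_N\mathbf 1_{B(x_i,3)}(x)\Bigr).
\end{equation*}
We apply Lemma \ref{anilem} and use that $\omega_i\leq\eta_i+C_N\ep^\gamma$. This gives, for all $y'\in\R^n$,
\begin{equation}\label{single}
\int\frac{|v\cdot\na\eta_i|(x)}{|x-y'|^{n-1}}\,dx\leq A(x_i)\bigl(C\theta_N\eta_i(y')+C_N\ep^\gamma\bigr).
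\end{equation}

Now let $y\in\R^n$ and let $y'$ be a point of $\overline\cG$ closest to $y$. Then $|x-y'|\leq2|x-y|$ for all $x\in\cG$. Moreover $S(y')\leq\chi(y)$: either $y\in\cG$ and $y'=y$, or $\chi(y)=1$. We multiply \eqref{single} by $C_0\delta_i$ and sum over the indices such that $|x_i-y|\leq R$. The other $\eta_i$ vanish on $B(y,2n+2)$, and $f$ vanishes outside $\cG$. We obtain
\begin{equation}\label{fbound}
\int_{B(y,2n+2)}\frac{|f(x)|}{|x-y|^{n-1}}\,dx\leq A(y)\bigl(C\theta_N\chi(y)+C_0C_N\,m(y)\bigr).
\end{equation}

\smallskip
\emph{Step 3: segments which avoid the balls.} Let $E$ be the union of the closed balls $\overline B(x_i,2\ep)$ for which $\delta_i=1$. For $\alpha\in\Z^n$ we set $B_\alpha=B(\alpha,n+1)$. Let $x\in\cG\cap B_\alpha$. The set of $z\in B_\alpha$ such that the segment $[x,z]$ meets $\overline B(x_i,2\ep)$ is empty unless $|x_i-x|\leq R$, and its measure is at most
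\begin{equation*}
C\min\Bigl(1,\frac\ep{|x-x_i|}\Bigr)^{n-1}\leq C\bigl(\eta_i(x)+\ep^\gamma\bigr),
\end{equation*}
because $\gamma\leq n-1$. Summing over the indices with $\delta_i=1$ and using $S(x)<1$, we find
\begin{equation}\label{shadow}
\bigl|\{z\in B_\alpha\ ;\ [x,z]\cap E\neq\emptyset\}\bigr|\leq C\Bigl(\frac1{C_0}+c_*\Bigr)\leq\frac14|B_\alpha|,
\end{equation}
provided that $C_0$ is large and $c_*$ is small. This fixes $C_0$.

For $x,x'\in\cG\cap B_\alpha$, let $p_\alpha(x,x',\cdot)$ be the uniform probability density on the set of $z\in B_\alpha$ such that neither $[x,z]$ nor $[z,x']$ meets $E$. This function is measurable in $(x,x',z)$, and $p_\alpha\leq2/|B_\alpha|$ by \eqref{shadow}.

\smallskip
\emph{Step 4: the corrector.} We first split $f$ into localized pieces of integral zero, all carried by $\cG$. For $\beta\in\Z^n$, let $\vartheta_\beta$ be the uniform probability density on $\cG\cap B(\beta,1)$. If $c_*$ is small enough in terms of $C_0$ and $N$, then \eqref{intS} shows that this set fills at least half of the ball, so that $\vartheta_\beta\leq C$. Let $\xi_\alpha=\xi(\cdot-\alpha)$, $\alpha\in\Z^n$, be a smooth nonnegative partition of unity with $\supp\xi\subset(-1,1)^n$. We set
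\begin{equation*}
J_{\alpha\beta}=\int\xi_\beta\,\chi\,v\cdot\na\xi_\alpha,\qquad f_\alpha=\xi_\alpha f+\sum_\beta J_{\alpha\beta}\vartheta_\beta.
\end{equation*}
We have $\sum_\beta J_{\alpha\beta}=-\int\xi_\alpha f$ and $\sum_\alpha J_{\alpha\beta}=0$. Therefore $\int f_\alpha=0$ and $\sum_\alpha f_\alpha=f$. The function $f_\alpha$ vanishes outside $\cG\cap B_\alpha$, and it vanishes identically unless $B_\alpha$ meets $\supp v$.

We define a vector measure $Y_\alpha$ through its action on continuous vector fields $\Phi$:
\begin{equation*}
\langle Y_\alpha,\Phi\rangle=\iiint f_\alpha(x)\,\vartheta_\alpha(x')\,p_\alpha(x,x',z)\Bigl(\int_{[x,z]}\Phi\cdot dl+\int_{[z,x']}\Phi\cdot dl\Bigr)dz\,dx'\,dx.
\end{equation*}
If $\Phi=\na\pi$, the expression in parentheses is $\pi(x')-\pi(x)$ and the integral is $-\int f_\alpha\pi$. Thus $\dive Y_\alpha=f_\alpha$. By construction $Y_\alpha$ is carried by $B_\alpha\setminus E$. Polar coordinates centered at $x\in B_\alpha$ show that
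\begin{equation*}
\int_{B_\alpha}\int_{[x,z]}|\Phi|\,|dl|\,dz\leq C\int_{B_\alpha}\frac{|\Phi(y)|}{|x-y|^{n-1}}\,dy.
\end{equation*}
We use this for both segments, together with the bounds on $p_\alpha$ and $\vartheta_\beta$. It follows that $Y_\alpha$ is a function and that, for almost every $y\in B_\alpha$,
\begin{equation*}
|Y_\alpha(y)|\leq C\int\frac{|f_\alpha(x)|}{|x-y|^{n-1}}\,dx+C\nl1{f_\alpha}\leq C\int_{B_\alpha}\frac{|f(x)|}{|x-y|^{n-1}}\,dx+C\int_{B_\alpha}\chi|v|.
\end{equation*}

The field $Y=\sum_\alpha Y_\alpha$ satisfies (i) and (ii). A point $y$ belongs to at most $C$ of the balls $B_\alpha$, and these are contained in $B(y,2n+2)$. From \eqref{intS} and \eqref{fbound} we conclude that
\begin{equation*}
|Y|\leq A\bigl(C\theta_N\chi+C_0C_N\,m\bigr).
\end{equation*}
We fix $N$ such that $C\theta_N\leq1/8$, and then $c_*$ as required in Steps 3 and 4. This gives (iii).
\end{proof}

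\section{Iteration and gradient estimate}\label{iter}

In this section we prove Proposition \ref{prop}. We may assume that $\varphi$ is not identically zero. The construction depends on three large parameters. We first choose $M\geq16$ in terms of $n$ and $q$, and then $L$ and $\Lambda$ in terms of $n$, $q$ and $M$. Constants denoted by $C$ do not depend on these parameters. Constants denoted by $K$ may depend on all three, so in the end they too depend only on $n$ and $q$.

For integers $k\geq0$ we set $\ell_k=M^{-k}\ell$. From now on we write $F_k$, $g_k$ and $\rho_k$ for $F_{\ell_k}$, $g_{\ell_k}$ and $\rho_{\ell_k}$, see \eqref{defFg}. Let $b_k=\rho_k*\rho_k*b$. Since $|b|\leq\varphi$,
\begin{equation}\label{bk}
|b_k|+\ell_k|\na b_k|\leq CF_k.
\end{equation}
We measure the relative oscillation of $\varphi$ at the scale $\ell_k$ by
\begin{equation*}
\sigma_k=L\,\frac{\ell_kg_k}{F_k},\qquad\tau_k=\min(1,\sigma_k),\qquad h_k=\max_{0\leq j\leq k}M^{-\frac{k-j}2}\tau_j.
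\end{equation*}
Thus $\tau_k\leq h_k\leq1$ and $h_{k+1}=\max(M^{-1/2}h_k,\tau_{k+1})$. We also introduce the closed sets
\begin{equation*}
H_k=\{\sigma_k\geq1\}\qquad\text{and}\qquad\cR_k=\{\tau_k=h_k\}\supset H_k.
\end{equation*}
At step $k$, the field will be replaced by $b_k$ on $H_k$, and it will be damped on $\cR_k$.

By Lemma \ref{avlem}(i),
\begin{equation}\label{slow}
\sigma_k(x)\leq\Bigl(1+\frac{|x-y|}{\ell_k}\Bigr)^{3n+4}\sigma_k(y),\quad\text{and the same holds for $\tau_k$ and $h_k$.}
\end{equation}
By Lemma \ref{avlem}(i)--(iii),
\begin{equation}\label{Fstep}
|F_{k+1}(x)-F_k(y)|\leq C_M\ell_kg_k(y)=\frac{C_M}L\,\sigma_k(y)F_k(y)\qquad\text{if }|x-y|\leq\ell_k.
\end{equation}
In view of \eqref{Fstep} and Lemma \ref{avlem}(v), we can take $L$ so large that
\begin{gather}
F_k(x)\leq2F_{k+1}(x)\qquad\text{if }x\notin H_k,\label{light}\\
x\in H_k\qquad\text{if }\dist(x,\supp\varphi)\geq\ell_k.\label{outside}
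\end{gather}

\begin{lem}\label{iterlem}
For a suitable choice of $M$, $L$ and $\Lambda$, there exist fields $z_k\in\Cs(\R^n)$ and bounded, compactly supported, divergence free fields $d_k$ such that
\begin{equation*}
z_0=b_0,\qquad z_{k+1}=\rho_{k+1}*(z_k+d_k),
\end{equation*}
and such that, for all $k\geq0$,
\begin{enumerate}
\item[(i)] $z_k=b_k$ on $H_k$;
\item[(ii)] $|z_k|\leq\Lambda F_k(1-h_k/2)$ and $\ell_k|\na z_k|\leq C_1\Lambda F_k$;
\item[(iii)] with the convention $\sup\emptyset=0$,
\begin{equation*}
|d_k(x)|\leq KF_k(x)\sup\{\tau_{k+1}(x')\ ;\ x'\in\cR_{k+1},\ |x'-x|\leq R\ell_k\}.
\end{equation*}
\end{enumerate}
\end{lem}
\begin{proof}
For $k=0$, (i) is trivial and (ii) follows from \eqref{bk} if $\Lambda$ is large. Suppose that $z_k$ satisfies (i) and (ii). All the statements are invariant under dilations of the space variable, so we may assume that $\ell_k=1$. We set
\begin{equation*}
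\ep=\ell_{k+1}=\frac1M,\qquad v=z_k-b_k,\qquad A=\Lambda F_k.
\end{equation*}
By (ii), \eqref{bk} and Lemma \ref{avlem}(i), $A$ and $v$ satisfy the first two hypotheses of Lemma \ref{cutlem} if $\Lambda$ is large.

Let $Z_a=\{x\ ;\ \dist(x,\supp v)\leq a\}$. This set is bounded, and it is empty if $v=0$. By (i) we have $\sigma_k\leq1$ on $\supp v$. From \eqref{slow} and \eqref{Fstep} we deduce that, for $L$ large,
\begin{equation}\label{active}
\sigma_k\leq C,\qquad\sigma_k\leq Ch_k\qquad\text{and}\qquad F_k\leq2F_{k+1}\qquad\text{on }Z_{3R}.
\end{equation}

\smallskip
\emph{Step 1: the points where the field is damped are sparse.} Let $(x_i)$ be a maximal family of points of $\cR_{k+1}\cap Z_{2R}$ with mutual distances at least $\ep$. The balls $B(x_i,\ep)$ cover $\cR_{k+1}\cap Z_{2R}$. We define
\begin{equation*}
\delta_i=\sup_{B(x_i,\ep)}\tau_{k+1}\in(0,1],
\end{equation*}
so that $\delta_i\leq C\tau_{k+1}(x_i)$ by \eqref{slow}. We claim that the function $m$ of Lemma \ref{cutlem} satisfies
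\begin{equation}\label{msmall}
m\leq CM^{-\kappa}h_k.
\end{equation}

Since $m=0$ outside $Z_{3R}$, let $x\in Z_{3R}$. In the sums below, $i$ runs over the indices such that $|x_i-x|\leq R$. The balls $B(x_i,\ep/2)$ are disjoint, so Lemma \ref{avlem}(i) and (iv) give
\begin{equation*}
\sum_ig_{k+1}(x_i)^r\leq CM^n\int_{B(x,2R)}g_{k+1}^r\leq CM^ng_k(x)^r.
\end{equation*}
By \eqref{active} we have $F_k(x)\leq CF_k(x_i)\leq CF_{k+1}(x_i)$, and therefore
\begin{equation*}
\sum_i\sigma_{k+1}(x_i)^r\leq CM^{n-r}\sigma_k(x)^r.
\end{equation*}
On the other hand, since $x_i\in\cR_{k+1}$, relations \eqref{active} and \eqref{slow} imply that
\begin{equation*}
\sigma_{k+1}(x_i)\geq\tau_{k+1}(x_i)\geq M^{-\frac12}h_k(x_i)\geq C^{-1}M^{-\frac12}\sigma_k(x).
\end{equation*}
Combining the last two inequalities, we get
\begin{equation*}
\sum_i\delta_i\leq C\sum_i\sigma_{k+1}(x_i)\leq CM^{n-r+\frac{r-1}2}\sigma_k(x)\leq CM^{\gamma-\kappa}h_k(x),
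\end{equation*}
which proves \eqref{msmall}. In particular $m\leq c_*$ if $M$ is large. Let $\chi$ and $Y$ be given by Lemma \ref{cutlem}.

If $y\in Z_R$ and $x\in\cR_{k+1}$ are such that $|x-y|<\ep$, then $x\in B(x_i,\ep)$ for some $i$. Hence $y\in B(x_i,2\ep)$ and $\delta_i\geq\tau_{k+1}(x)=h_{k+1}(x)$. Lemma \ref{cutlem}(ii) thus gives
\begin{align}
\chi(y)\geq h_{k+1}(x)\qquad&\text{if }y\in Z_R,\ x\in\cR_{k+1}\text{ and }|x-y|<\ep,\label{damp}\\
\chi(y)=1\text{ and }Y(y)=0\qquad&\text{if }y\in Z_R\text{ and }\dist(y,H_{k+1})<\ep.\label{kill}
\end{align}

\smallskip
\emph{Step 2: passing to a finer mollification of $b$.} The kernel $\rho_{k+1}-\rho_k*\rho_k$ has integral zero. It is therefore the divergence of a field $a\in C_0^\infty(B(0,1))$, which depends only on $M$ and $n$. With superscripts denoting components, we define the skew-symmetric matrix
\begin{equation*}
\Psi^{\mu\nu}=a^\nu*b^\mu-a^\mu*b^\nu.
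\end{equation*}
Since $\dive b=0$, we have $\sum_\nu\partial_\nu\Psi^{\mu\nu}=(\rho_{k+1}*b-b_k)^\mu$. Moreover $|\Psi|+|\na\Psi|\leq C_MF_k$. As in \cite{hi}, we apply a cut-off to this potential. Let $\theta:\R^n\to[0,1]$ be smooth, equal to $1$ where $\dist(\cdot,H_{k+1})<\ep/2$, supported where $\dist(\cdot,H_{k+1})<\ep$, and such that $|\na\theta|\leq CM$. The field $w$ with components
\begin{equation*}
w^\mu=\sum_\nu\partial_\nu(\theta\Psi^{\mu\nu})
\end{equation*}
is divergence free and compactly supported, and $|w|\leq C_MF_k$.

We now set $d_k=Y-\chi v+w$, which is divergence free, and
\begin{equation}\label{ztilde}
\widetilde z=z_k+d_k=(1-\chi)z_k+\chi b_k+Y+w,\qquad z_{k+1}=\rho_{k+1}*\widetilde z.
\end{equation}
By Lemma \ref{cutlem}(iii), $|Y-\chi v|(x)\leq KF_k(x)\sum_{|x_i-x|\leq R}\delta_i$, and this sum has at most $CM^n$ terms. The field $w$ is supported within distance $\ep$ of $H_{k+1}$, which is a subset of $\cR_{k+1}$ where $\tau_{k+1}=1$. This proves (iii).

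\smallskip
\emph{Step 3: proof of (i) for $z_{k+1}$.} Let $\dist(y,H_{k+1})<\ep/2$. If $y\in Z_R$ we can use \eqref{kill}, and if $y\notin Z_R$ we have $v(y)=Y(y)=0$. In both cases $\widetilde z(y)=b_k(y)+w(y)=(\rho_{k+1}*b)(y)$. Since $\rho_{k+1}$ is supported in $B(0,\ep/2)$, it follows that $z_{k+1}=b_{k+1}$ on $H_{k+1}$.

\smallskip
\emph{Step 4: proof of (ii) for $z_{k+1}$.} Both bounds follow if we show that, for every $x$,
\begin{equation}\label{goal}
|\widetilde z(y)|\leq\Lambda F_{k+1}(x)\Bigl(1-\frac{h_{k+1}(x)}2\Bigr)\qquad\text{for almost every }y\in B(x,\ep/2).
\end{equation}
If $y\notin Z_R$, then $|\widetilde z(y)|=|b_k(y)+w(y)|\leq C_MF_{k+1}(x)$ by Lemma \ref{avlem}(i) and (ii). So \eqref{goal} holds in this case if $\Lambda$ is large.

Assume now that $y\in Z_R$, and write $h=h_k(y)$ and $\chi=\chi(y)$. By \eqref{kill}, $w(y)=0$ unless $\chi=1$. Hence, for $\Lambda$ large,
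\begin{equation*}
|\chi b_k(y)+w(y)|\leq C_M\chi F_k(y)\leq\frac\chi8\,\Lambda F_k(y).
\end{equation*}
By \eqref{Ybound} and \eqref{msmall}, for $M$ large,
\begin{equation*}
|Y(y)|\leq\Lambda F_k(y)\Bigl(\frac\chi8+\frac h{16}\Bigr).
\end{equation*}
By \eqref{Fstep} and \eqref{active}, for $L$ large, $F_k(y)\leq(1+h/32)F_{k+1}(x)$. We insert these three bounds and the induction hypothesis in \eqref{ztilde}. We obtain $|\widetilde z(y)|\leq\Lambda F_{k+1}(x)\,\Theta$, where
\begin{align*}
\Theta&=\Bigl(1+\frac h{32}\Bigr)\Bigl[(1-\chi)\Bigl(1-\frac h2\Bigr)+\frac\chi4+\frac h{16}\Bigr]\\
&\leq(1-\chi)\Bigl(1-\frac h2\Bigr)+\frac\chi4+\frac h8\\
&\leq1-\frac58\chi-\frac38(1-\chi)h.
\end{align*}
We used that the square bracket is at most $2$, and then that $h\leq\chi+(1-\chi)h$. In particular
\begin{equation*}
\Theta\leq1-\frac\chi2\qquad\text{and}\qquad\Theta\leq1-\frac38h.
\end{equation*}
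If $x\in\cR_{k+1}$, then \eqref{goal} follows from the first of these inequalities and \eqref{damp}. If $x\notin\cR_{k+1}$, then $h_{k+1}(x)=M^{-1/2}h_k(x)\leq CM^{-1/2}h\leq h/2$ for $M$ large, and \eqref{goal} follows from the second one.

The conditions imposed on $M$ involve only $n$ and $q$, and those imposed on $L$ and $\Lambda$ involve only $n$, $q$ and $M$. None of them depends on $k$, so the induction is complete.
\end{proof}

The parameters $M$, $L$ and $\Lambda$ are now fixed. The next lemma adds up the costs of all the steps.

\begin{lem}\label{sumlem}
Let $K_1=(1+(R+1)M)^{6n+8}$. For every integer $J\geq1$, the function
\begin{equation*}
\Gamma_J=\sum_{k=1}^J\frac{F_k\tau_k}{\ell_k}\,\mathbf 1_{\{h_k\leq K_1\tau_k\}}
\end{equation*}
satisfies $\nl q{\Gamma_J}\leq K\nl q{\na\varphi}$, with $K$ independent of $J$.
\end{lem}
\begin{proof}
We first show that
\begin{equation}\label{GammaH}
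\Gamma_J\leq K(G+\Gamma),\qquad\text{where}\quad\Gamma=\sum_{k\geq0}\frac{F_k}{\ell_k}\mathbf 1_{H_k}.
\end{equation}
Fix $x$ and set $c_k=F_k(x)\tau_k(x)/\ell_k$. We say that an index $k\in\{1,\dots,J\}$ is counted if $h_k(x)\leq K_1\tau_k(x)$, and that it is heavy if $x\in H_k$. Heavy indices are counted. Suppose that $k$ is counted, that $j<k$ and that none of the indices $j,\dots,k-1$ is heavy. Then $\tau_j(x)\leq K_1M^{(k-j)/2}\tau_k(x)$ by the definition of $h_k$, and $F_j(x)\leq2^{k-j}F_k(x)$ by \eqref{light}. As $M\geq16$, we get
\begin{equation*}
c_j\leq K_1\bigl(2M^{-\frac12}\bigr)^{k-j}c_k\leq K_12^{-(k-j)}c_k.
\end{equation*}
Hence a heavy index $k$, together with the block of non-heavy indices just before it, contributes at most $(1+K_1)F_k(x)/\ell_k$ to $\Gamma_J(x)$. There may remain a final block of non-heavy indices. If it contains a counted index, and $k$ is the last one, then this block contributes at most $(1+K_1)c_k\leq(1+K_1)Lg_k(x)\leq KG(x)$. This proves \eqref{GammaH}.

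We now estimate $\Gamma$. Let $x\in H_k$, let $j\geq1$ and let $y$ be such that $1+|x-y|/\ell_k\leq2^j$. By Lemma \ref{avlem}(i) and (iii), $g_k\leq C2^{j(n+1)}G(y)$ on the segment $[x,y]$. Since $F_k(x)\leq L\ell_kg_k(x)$, Lemma \ref{avlem}(iii) yields
\begin{equation*}
\varphi(y)\leq|\varphi(y)-F_k(y)|+|F_k(y)-F_k(x)|+F_k(x)\leq K_22^{j(n+2)}\ell_kG(y)
\end{equation*}
for some constant $K_2$. Let $\varphi_{jk}$ be equal to $\varphi$ on the set $\{\varphi\leq K_22^{j(n+2)}\ell_kG\}$ and to $0$ elsewhere. Splitting the integral which defines $F_k(x)$ into the regions $2^{j-1}\leq1+|x-y|/\ell_k<2^j$, we obtain
\begin{equation*}
F_k(x)\mathbf 1_{H_k}(x)\leq C\sum_{j\geq1}\frac{2^{-j(n+3)}}{|B(x,2^j\ell_k)|}\int_{B(x,2^j\ell_k)}\varphi_{jk}.
\end{equation*}
At a given point and for a given $j$, the nonzero terms of $\sum_k\varphi_{jk}/\ell_k$ form a geometric progression of ratio $M$ bounded by $K_22^{j(n+2)}G$. Their sum is at most twice this bound. So, for every nonnegative $\psi\in L^{q'}$, Fubini's theorem gives
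\begin{equation*}
\int\Gamma\psi\leq C\sum_{j\geq1}2^{-j(n+3)}\int\sum_k\frac{\varphi_{jk}}{\ell_k}\,\cM\psi\leq K\int G\,\cM\psi\leq K\nl qG\nl{q'}\psi.
\end{equation*}
Thus $\nl q\Gamma\leq K\nl qG$. The lemma follows from \eqref{GammaH} and \eqref{maxG}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop}]
If $\dist(x,\supp\varphi)\geq\ell_J$, then $z_J(x)=b_J(x)=0$ by \eqref{outside} and Lemma \ref{iterlem}(i). We can therefore choose $J$ so large that $z=z_J$ belongs to $\Cs(\Om)$. We have
\begin{equation*}
z=\rho_J*\dots*\rho_1*b_0+\sum_{k=1}^J\Xi_k,\qquad\Xi_k=\rho_J*\dots*\rho_k*d_{k-1}.
\end{equation*}
The kernel $\rho_J*\dots*\rho_k$ is a probability density supported in $B(0,\ell_k)$, and the $L^1$ norm of its gradient is at most $C_1/\ell_k$. Hence the gradient of the first term is bounded in $L^q$ by $\nl q{\na b_0}$, and this term differs from $b_0$ by at most $\ell\nl q{\na b_0}$ in $L^q$.

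By Lemma \ref{iterlem}(iii), $\Xi_k(x)$ and $\na\Xi_k(x)$ vanish unless there is a point $x'\in\cR_k$ with $|x'-x|\leq(R+1)M\ell_k$. For any such point, \eqref{slow} gives
\begin{equation*}
K_1^{-\frac12}h_k(x)\leq h_k(x')=\tau_k(x')\leq K_1^{\frac12}\tau_k(x).
\end{equation*}
Using Lemma \ref{iterlem}(iii) again, together with Lemma \ref{avlem}(i) and (ii), we deduce that
\begin{equation*}
\sum_{k=1}^J\Bigl(|\na\Xi_k|+\frac{|\Xi_k|}{\ell_k}\Bigr)\leq K\Gamma_J.
\end{equation*}
Since $\ell_k\leq\ell$, Lemma \ref{sumlem} gives the required estimate.
\end{proof}

\section{Passing to the limit}\label{paslim}

We can now prove Theorem \ref{mainthm}. Condition \eqref{hyp} is clearly necessary, so let us assume that it holds. If $\Om'$ is a connected component of $\Om$, then the fields $u_j\mathbf 1_{\Om'}$ and $u\mathbf 1_{\Om'}$ satisfy \eqref{hyp} in $\Om'$. Moreover, $u$ is the sum in $W^{1,q}$ of the fields $u\mathbf 1_{\Om'}$. We may therefore assume that $\Om$ is connected.

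We first produce the rough fields to which Proposition \ref{prop} will be applied. This is the only place where the convergence of $\dive u_j$ in $L^1$ is used.

\begin{lem}\label{flowlem}
For every $\ell\in(0,1)$ there exist a Lipschitz function $\varphi\geq0$ with compact support in $\Om$ and a measurable vector field $b$ such that
\begin{equation*}
\dive b=0\ \text{ in }\R^n,\qquad|b|\leq\varphi,\qquad\nl q{b-u}\leq\ell,\qquad\nl q{\na\varphi}\leq\nl q{\na u}+1.
\end{equation*}
\end{lem}
\begin{proof}
Choose $j$ such that $\|u_i-u\|_{W^{1,q}}\leq\ell/4$ for all $i\geq j$, and set $v=u_j$. Since $\Om$ is connected, there is a smooth, bounded and connected open set $U$ such that $\supp v\subset U$ and $\overline U\subset\Om$. Let $\zeta\in C_0^\infty(\Om)$ be nonnegative and equal to $1$ on $U$, and let $\eta>0$ be such that $\eta\|\zeta\|_{W^{1,q}}\leq\ell/4$. We claim that, for some $i\geq j$, the function $\psi=|v-u_i|+\eta\zeta$ satisfies
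\begin{equation}\label{cut}
\Bigl|\int\pi\dive v\Bigr|\leq\int\psi|\na\pi|\qquad\text{for all }\pi\in C_0^\infty(\R^n).
\end{equation}

Let $a=\int_U|\na\pi|$ and let $\overline\pi$ be the mean of $\pi$ on $U$. If $a=0$, then $\pi$ is constant on $U$ and the left-hand side vanishes. Otherwise, given $\lambda>0$, we write $\pi-\overline\pi=\pi_1+\pi_2$, where $\pi_1$ is the truncation of $\pi-\overline\pi$ at the levels $\pm\lambda a$. The Sobolev--Poincar\'e inequality in $U$ gives
\begin{equation*}
\int_U|\pi_2|\leq(\lambda a)^{-\frac1{n-1}}\int_U|\pi-\overline\pi|^{\frac n{n-1}}\leq C_U\lambda^{-\frac1{n-1}}a.
\end{equation*}
We can thus fix $\lambda$, independently of $\pi$, so that $|\int\pi_2\dive v|\leq\eta a/2$. Next,
\begin{align*}
\Bigl|\int\pi_1\dive v\Bigr|&=\Bigl|\int(u_i-v)\cdot\na\pi_1+\int\pi_1\dive u_i\Bigr|\\
&\leq\int|v-u_i||\na\pi|+\lambda a\nl1{\dive u_i}.
\end{align*}
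By \eqref{hyp} we can fix $i\geq j$ such that $\lambda\nl1{\dive u_i}\leq\eta/2$. Since $\int\dive v=0$ and $a\leq\int\zeta|\na\pi|$, we obtain \eqref{cut}.

By \eqref{cut}, the linear form $\psi\na\pi\mapsto-\int\pi\dive v$ is well defined on a subspace of $L^1(\R^n;\R^n)$, and its norm is at most $1$. The Hahn--Banach theorem provides a measurable field $e$ such that $|e|\leq1$ and $\dive(\psi e)=\dive v$. We set
\begin{equation*}
b=v-\psi e,\qquad\varphi=|v|+\psi.
\end{equation*}
As $\|v-u\|_{W^{1,q}}\leq\ell/4$ and $\|\psi\|_{W^{1,q}}\leq3\ell/4$, these have the required properties.
\end{proof}

Let $\ell\in(0,1)$, let $b$ and $\varphi$ be given by Lemma \ref{flowlem}, and let $b_0=\rho_\ell*\rho_\ell*b$. Then
\begin{gather*}
\nl q{\na b_0}\leq\nl q{\na u}+\frac{C_1}\ell\nl q{b-u}\leq\nl q{\na u}+C_1,\\
\nl q{b_0-u}\leq\ell\bigl(1+\nl q{\na u}\bigr).
\end{gather*}
Proposition \ref{prop} gives a field $z^\ell\in\Cs(\Om)$ such that
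\begin{equation*}
\nl q{\na z^\ell}+\frac1\ell\nl q{z^\ell-u}\leq C\bigl(1+\nl q{\na u}\bigr).
\end{equation*}
As $\ell\to0$, the fields $z^\ell$ stay bounded in $W^{1,q}$ and converge to $u$ in $L^q$. Since $1<q<\infty$, they converge to $u$ weakly in $W^{1,q}$. The closed subspace $V^q(\Om)$ is weakly closed, so $u\in V^q(\Om)$. Theorem \ref{mainthm} is proved, and with it Theorem \ref{th1}.

\section{A counterexample for $q=1$}\label{counter}

The gain $M^{-\kappa}$ in \eqref{msmall} disappears as $q\to1$. We show here that the result itself fails at the endpoint.

\begin{prop}
There exists a bounded connected open set $\Om\subset\R^2$ such that $V^1(\Om)\neq\Vh^1(\Om)$.
\end{prop}
\begin{proof}
Kahane \cite{kahane} constructed a probability measure $\mu$ on $\R$ whose support $E$ is a compact set of Lebesgue measure zero and whose distribution function $\Phi$ belongs to the Zygmund class:
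\begin{equation*}
|\Phi(s+t)+\Phi(s-t)-2\Phi(s)|\leq C|t|\qquad\text{for all }s,t\in\R.
\end{equation*}
The second derivatives of the Poisson integral of a bounded function of this class are bounded by $C/x_2$ in the half-plane $\{x_2>0\}$, see \cite[Chapter V, \S4]{stein}. Hence the Poisson integral $p$ of $\mu=\Phi'$ satisfies $x_2|\na p|\leq C$.

Let $t>0$ and $p_t(x)=p(x_1,x_2+t)$. This function is harmonic and smooth in the closed half-plane. For $v\in\Cs(\R^2)$, integrations by parts give
\begin{multline*}
\int_{x_2>0}x_2\bigl[\partial_1p_t\,(\partial_2v_1+\partial_1v_2)+\partial_2p_t\,(\partial_2v_2-\partial_1v_1)\bigr]\\
=-\int_{x_2>0}v\cdot\na p_t=\int_\R p(s,t)\,v_2(s,0)\,ds.
\end{multline*}
Letting $t\to0$, we obtain
\begin{equation}\label{trace}
\Bigl|\int_\R v_2(s,0)\,d\mu(s)\Bigr|\leq C\nl1{\na v}\qquad\text{for all }v\in\Cs(\R^2).
\end{equation}

Let $B$ be an open disk containing $E\times\{0\}$, let $\Om=B\setminus(E\times\{0\})$, and let $u\in\Cs(B)$ be equal to $(0,1)$ near $E\times\{0\}$. The set $E\times\{0\}$ can be covered by finitely many disks the sum of whose radii is arbitrarily small. So there are smooth functions equal to $1$ near this set with arbitrarily small $W^{1,1}$ norm, and consequently $u\in\Vh^1(\Om)$. On the other hand, if $z\in\Cs(\Om)$, then \eqref{trace} applied to $v=u-z$ gives $1\leq C\nl1{\na(u-z)}$. Thus $u\notin V^1(\Om)$.
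\end{proof}

\end{document}
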